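\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ind}{ind}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}

\begin{document}

\title[Local-global principle over two-dimensional global fields]
{Local-global principle for symplectic hermitian spaces over function fields of curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
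Let $F=k(C)$ be the function field of a curve over a number field and $D$ a central simple $F$-algebra, of any index, with a symplectic involution. We prove a Hasse--Minkowski theorem for hermitian spaces over $D$. It gives local-global principles for torsors and projective homogeneous spaces under groups of type $C$ over $F$, and Springer's odd degree theorem for symplectic involutions over $F$. For quadratic forms, we show that the local-global principle for isotropy fails over such fields in every dimension at least $5$.
\end{abstract}

\maketitle

Let $k$ be a number field, $C$ a smooth projective geometrically integral curve over $k$, and $F=k(C)$. For a place $v$ of $k$ put $F_v=k_v(C)$. For a closed point $x$ of $C$, let $F_x$ be the completion of $F$ at $x$.

For finite $v$ the field $F_v$ is semi-global, and isotropy over such fields can be tested on completions. This was proved for quadratic forms by Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS}, and for hermitian spaces over non-dyadic $p$-adic function fields by Wu \cite{Wu}. Guhan \cite{Guhan} allowed any residue field of characteristic not $2$ for algebras of exponent $2$ and index at most $4$, and gave an application to odd degree extensions. Gille and Parimala \cite{GP} treat all twisted flag varieties outside a few residue characteristics. Mehmeti \cite{Me} needs no condition on the characteristic, but uses all rank one valuations.

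These theorems form the local half of a Hasse--Minkowski theory for $F$. Much less is known about the global half, the passage from the $F_v$ to $F$, where field patching is not available. Kato \cite{Kato} proved a Hasse principle for $H^3$, and hence for $3$-fold Pfister forms. Colliot-Th\'el\`ene conjectured a Hasse principle for torsors under simply connected groups. For groups defined over $k$, many cases are due to Parimala and Preeti \cite{PP}. For classical groups defined only over $F$, Preeti \cite{Pr} has results under restrictions on the index. For isotropy, the Hasse principle fails for quadratic forms of dimension $5$ \cite{CCS}. Benoist \cite{Ben} recently determined which elements of $F$ are represented by a quadratic form of rank at least $5$ defined over $k$.

We settle the global half for symplectic involutions, in every rank and index and for every number field (cf.\ \ref{main1}, \ref{main2}, \ref{main3}).

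\begin{theorem}\label{A}
Let $D$ be a central simple $F$-algebra with a symplectic involution, and let $h$ and $f$ be hermitian spaces over $D$. If $h$ represents $f$ over $F_v$ for every place $v$ and over $F_x$ for every closed point $x$, then $h$ represents $f$ over $F$.
\end{theorem}

\begin{theorem}\label{B}
Let $G$ be a semisimple simply connected group over $F$ whose simple factors are all of type $C$. Then $H^1(F,G)\to\prod_vH^1(F_v,G)$ is injective.
\end{theorem}

\begin{theorem}\label{C}
Let $\sigma$ be a symplectic involution on a central simple $F$-algebra $A$. Let $X$ be the variety of flags of isotropic right ideals of reduced dimensions $n_1<\dots<n_l$. Then $X(F)\neq\emptyset$ if and only if $\ind(A)$ divides every $n_i$ and $X$ has a point over the completion of $F$ at every rank one valuation.
\end{theorem}

Whether an anisotropic involution of the first kind stays anisotropic over extensions of odd degree is a well known open question. It holds in index $2$ \cite{PSS} and, by a recent result of Nokhodkar \cite{No}, for Galois extensions. We obtain the following case (\ref{springer}).

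\begin{cor}\label{D}
An anisotropic symplectic involution on a central simple $F$-algebra stays anisotropic over every extension of $F$ of odd degree.
\end{cor}

One might expect Theorem \ref{A} to hold for quadratic forms of large dimension. It does not (\ref{counter1}).

\begin{theorem}\label{E}
In every dimension at least $5$ there is an anisotropic quadratic form over $F=\Q(\sqrt2)(y)$ which is isotropic over every $F_v$ and every $F_x$.
\end{theorem}

The same construction shows that the semi-global theorems do not extend to surfaces, even for forms of large dimension (\ref{counter2}). We do not prove Theorem \ref{B} for types $A$ and $D$, and the odd degree question over arbitrary fields remains open.

The proof of Theorem \ref{A} uses no bound on the index and no classification by invariants. Two forms in general position over $D$ are isometric as soon as certain $3$-fold Pfister forms, defined on their spectral curve, are hyperbolic. We move the pair of forms in a linear system until Kato's theorem applies to these Pfister forms. The relevant local solutions can be arranged to degenerate only at points where $D$ splits, and such degeneration is harmless. The combination of approximation in a linear system with Kato's theorem occurs, for quadratic forms, in the work of Pop \cite{Pop} and Benoist \cite{Ben}. The linear algebra of a pair of alternating forms is classical; see \cite{BGT} for algebras with involution.

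In \S\ref{prel} we fix notation and state Kato's theorem. The criterion for isometry is in \S\ref{pairs}. In \S\ref{cdvf} we study forms over complete discretely valued fields. In \S\ref{local} we put local solutions in general position, and in \S\ref{approx} we approximate them. The main theorems are proved in \S\ref{main} and the counterexamples in \S\ref{quad}.

\section{Preliminaries}\label{prel}

Let $E$ be a field of characteristic $0$ and $D$ a central simple $E$-algebra with a symplectic involution $a\mapsto a^*$. We do not assume that $D$ is a division algebra. For a matrix $g$ over $D$, let $g^*$ be its conjugate transpose, and let $\Sym_r(D)=\{h\in M_r(D)\mid h^*=h\}$. A \emph{form of rank $r$} is an invertible element of $\Sym_r(D)$. By Morita equivalence, every hermitian space for a symplectic involution may be viewed as a form over the underlying division algebra, or as an alternating space if the algebra is split. Witt cancellation holds \cite[Chapter 7]{Sch}.

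Let $h$ and $f$ be forms of ranks $r$ and $r-m$. A \emph{solution} over an extension $E'/E$ is a pair
$$(g,b)\in \GL_r(D_{E'})\times\Sym_m(D_{E'})\quad\text{with}\quad g^*hg=f\perp b .$$
Modules over $D_{E'}$ are determined by their dimension. So a solution exists if and only if $f$ is an orthogonal summand of $h$ over $E'$, and we then say that $h$ \emph{represents} $f$. The case $m=0$ is isometry, and the case of a hyperbolic plane $f$ is isotropy. The group $\Sp(h)(E')\times\GL_m(D_{E'})$ acts on the solutions by
\begin{equation}\label{action}
(\gamma,\mu)\cdot(g,b)=\bigl(\gamma\, g\,\mathrm{diag}(1,\mu),\ \mu^*b\mu\bigr).
\end{equation}
By Witt cancellation this action is transitive.

The \emph{corank} of an element of a central simple algebra is the dimension of its kernel as a matrix over a splitting field. An algebra containing an element of corank one is split, because that element generates a right ideal of reduced codimension one.

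Let $L$ be a finite extension of $F$, $v$ a place of $k$, and $L'$ a field factor of $L\otimes_kk_v$. If $v$ is finite, a \emph{test field} above $v$ is the completion of such an $L'$ at a rank one valuation which is trivial on $k_v$ or extends $v$. If $v$ is real, a test field is a real closure of such an $L'$.

\begin{theorem}[Kato]\label{kato}
A $3$-fold Pfister form over $L$ which is hyperbolic over every test field is hyperbolic.
\end{theorem}

\begin{proof}
Such a form is detected by its class in $H^3(\,\cdot\,,\mathbb Z/2)$ \cite{MS}. By \cite[Theorem 0.8]{Kato} it suffices to show that it is hyperbolic over each $L'$. For finite $v$ this is \cite[Proposition 5.2]{Kato}; it also follows from \cite{Me}. For archimedean $v$ it follows from the theorem of Tsen and from Witt's theorem that a totally indefinite form of dimension at least $3$ over the function field of a real curve is isotropic.
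\end{proof}

\section{Pairs of forms}\label{pairs}

Let $a$ and $a'$ be forms of rank $r$ over $D$. Put $n=r\deg D$ and $u=a^{-1}a'$. The element $u$ is symmetric for the symplectic involution $\tau(y)=a^{-1}y^*a$ of $M_r(D)$, so its eigenvalues have even multiplicity. We call the pair \emph{generic} if $u$ has $n/2$ distinct eigenvalues. This is a nonempty Zariski open condition on $a'$.

\begin{prop}\label{spectral}
Suppose that $(a,a')$ is generic. Then $E[u]$ is a product of fields $L_i$, and the centralizer of $u$ is a product of quaternion algebras $Q_i$ over $L_i$, with $Q_i$ Brauer equivalent to $D_{L_i}$. Let $u_i$ be the image of $u$ in $L_i$ and $N_i$ the norm form of $Q_i$. If every form $\pi_i=\langle1,-u_i\rangle\otimes N_i$ is hyperbolic, then $a\simeq a'$.
\end{prop}

\begin{proof}
Over an algebraic closure, $a$ is an alternating form and $u$ is self-adjoint. The generalized eigenspaces of $u$ are mutually orthogonal nondegenerate planes. A self-adjoint operator of a symplectic plane is a scalar. So $u$ is semisimple, its centralizer is a product of copies of $M_2$, and $\tau$ induces the canonical involution on each copy. The statement on Brauer classes is the centralizer theorem.

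If $\pi_i$ is hyperbolic, then $u_i$ is a reduced norm from $Q_i$. If this holds for all $i$, then $u=\tau(q)q$ for some $q\in\prod Q_i^*$. Hence $a'=au=q^*aq$.
\end{proof}

Observe that $\pi_i$ is hyperbolic over any extension of $L_i$ which splits $D$ or in which $u_i$ is a square.

\section{Hermitian spaces over complete discretely valued fields}\label{cdvf}

\begin{lemma}\label{integral}
Let $O$ be a complete discrete valuation ring of residue characteristic $0$, and $\DD$ an Azumaya $O$-algebra with a symplectic involution. Let $h$ and $f$ be invertible hermitian matrices over $\DD$. If there is a solution over the fraction field, then there is one with $g\in\GL_r(\DD)$.
\end{lemma}

\begin{proof}
Consider the projective $O$-scheme of totally isotropic direct summands of $h\perp-f$ having the same rank as $f$. The graph of an embedding of $f$ in $h$ is a point over the fraction field, so there is a point over the residue field. Thus $\bar h\perp-\bar f$ has a summand isometric to the hyperbolic form $\bar f\perp-\bar f$. By cancellation, $\bar h\simeq\bar f\perp\bar b$. Lift $\bar b$, and apply Hensel's lemma to the smooth map $g\mapsto g^*hg$.
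\end{proof}

For the rest of this section $E=\kappa((t))$, with $\kappa$ a number field. Let $D\neq E$ be a division algebra of exponent $2$ over $E$. It is Brauer equivalent to $D_0\otimes(a,t)$, where $D_0$ is a $\kappa$-algebra of index at most $2$ and $a\in\kappa^*$. After multiplying $t$ by a constant, we are in one of two cases.
\begin{enumerate}
\item[(i)] $D=D_0\otimes_\kappa E$ with $D_0$ a quaternion algebra. We take the canonical involution and put $j=t$.
\item[(ii)] $D=D_0\otimes_\kappa(a,t)$, where $\kappa(\sqrt a)$ is a quadratic extension and $D_0\otimes\kappa(\sqrt a)$ is a division algebra of degree $1$ or $2$. We take the tensor product of an orthogonal involution $\tau_0$ of $D_0$ with the canonical involution. We let $j$ be the standard generator with $j^2=t$.
\end{enumerate}
In both cases $j$ is a parameter of the valuation ring $\Lambda$ of $D$. Put $\bar D=\Lambda/\Lambda j$. After diagonalizing and rescaling, a form over $D$ can be written as $h=h_1\perp h_2j$, with $h_1$ and $h_2$ invertible over $\Lambda$. The form $h$ is anisotropic if and only if the residue forms $\bar h_1$ and $\bar h_2$ are, and it is hyperbolic if they are \cite{La}.

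In case (i), both residue forms are hermitian for the canonical involution of $D_0$. In case (ii), $\bar D=D_0\otimes\kappa(\sqrt a)$, the form $\bar h_1$ is hermitian for a unitary involution, and $\bar h_2$ is skew-hermitian for $\tau_0\otimes1$. So \emph{the residue forms are always of symplectic or unitary type}.

\begin{prop}\label{hyp}
If $h$ is hyperbolic over $\kappa_w((t))$ for every place $w$ of $\kappa$, then $h$ is hyperbolic.
\end{prop}

\begin{proof}
Extend scalars to $\kappa_w[[t]]$. Let $M=M_1\oplus M_2$ be the lattice underlying $h_1\perp h_2j$, and put $M'=M_1j\oplus M_2$. Let $W$ be a Lagrangian of $h$ over $\kappa_w((t))$. The image of $W\cap M$ in $M/M'$ is totally isotropic for $\bar h_1$. The image of $W\cap M'$ in $M'/Mj$ is totally isotropic for $\bar h_2$. The $\kappa_w$-dimensions of these two images add up to
$$\dim\,(W\cap M)/(W\cap M)j=\tfrac12\dim M/Mj .$$
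Each image has at most half the dimension of its ambient space, so both are Lagrangians.

Hence $\bar h_1$ and $\bar h_2$ are hyperbolic over every $\kappa_w$. Forms of symplectic or unitary type over number fields satisfy the Hasse principle for isometry \cite[Chapter 10]{Sch}. So $\bar h_1$ and $\bar h_2$ are hyperbolic, and so is $h$.
\end{proof}

\begin{prop}\label{oddcdvf}
If $h$ is anisotropic and $E'/E$ has odd degree, then $h_{E'}$ is anisotropic.
\end{prop}

\begin{proof}
Let $\kappa'$ be the residue field of $E'$. We first check that the residue forms stay anisotropic over $\kappa'$. When the form is of symplectic type, or $\bar D$ is commutative, isotropy is detected by a quadratic trace form, and Springer's theorem applies. There remains a unitary form over a quaternion algebra. Rank $1$ is clear, and rank $2$ follows from \cite{BL}. In rank at least $3$, the variety of isotropic $\bar D$-lines has points at all finite places. If it has a $\kappa'$-point, it has points at all real places too, since $[\kappa':\kappa]$ is odd. It then has a $\kappa$-point, by Harder's Hasse principle for projective homogeneous spaces \cite{Ha}.

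We may therefore assume that $E'=E(\varpi)$, where $\varpi^e$ is a parameter of $E$ and $e$ is odd. Let $\nu$ be the valuation of $D$, with values in $\frac12\mathbb Z$. Write $h=\langle a_1,\dots,a_r\rangle$. As the residue forms are anisotropic, $\nu(h(y,y))=\min_i(\nu(a_i)+2\nu(y_i))$ for $y\in D^r$. Consequently
$$2\nu(h(y,y'))\geq\nu(h(y,y))+\nu(h(y',y')).$$
Now let $y=\sum_{i<e}y^{(i)}\varpi^i\neq0$, with $y^{(i)}\in D^r$. The nonzero terms $h(y^{(i)},y^{(i)})\varpi^{2i}$ have distinct values modulo $\frac12\mathbb Z$. By the inequality, every cross term has value strictly larger than the least of these. So $h(y,y)\neq0$.
\end{proof}

\section{Local solutions in general position}\label{local}

In this section and the next, we fix an algebra $D$ over $F$ with a symplectic involution, and forms $h$ and $f$ of ranks $r$ and $r-m$. \emph{We assume that there are solutions over all $F_v$ and all $F_x$.} Put $n=r\deg D$.

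Choose an $F$-basis of $D$ consisting of symmetric and skew elements. It gives coordinates on the spaces of matrices, of hermitian matrices and of skew-hermitian matrices over $D$. In particular it identifies $M_r(D)\times\Sym_m(D)$ with an affine space $\A^d$. Choose a dense open set $U\subset C$ over which this basis spans an Azumaya algebra $\DD$, and over which $h$ and $f$ are invertible matrices with entries in $\DD$. A subscript $v$ denotes base change to $k_v$. A closed point of $U$ or of $U_v$ is \emph{split} if the fibre of $\DD$ at that point is split.

There is a split point $P\in U$. Indeed, let $C'\to C$ be the normalization in a finite splitting field $F(\phi)$ of $D$, with $\phi$ nonconstant. The map $C'\to C\times\mathbb P^1$ is birational onto its image. So for almost all $\lambda\in k$, the points of $\phi^{-1}(\lambda)$ lie above $U$ and have the same residue fields as their images. These images are split.

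Let $\OO$ be the Dedekind ring of functions on $C\setminus P$. Choose a nonconstant $t\in\OO$ vanishing on $C\setminus U$, let $T$ be its set of zeros, and replace $U$ by $C\setminus T$. For each $x\in T$, fix a solution $\theta_x$ over $F_x$. For a closed point $z$ of $C_v$, let $F_z$ denote the completion of $F_v$ at $z$.

\begin{lemma}\label{position}
Let $Y\supset T_v$ be a finite set of closed points of $C_v\setminus P_v$, and put $W=C_v\setminus(P_v\cup Y)$. Let $Z\subset\A^e_W$ be a closed subset whose fibres have codimension at least $2$. Given $\xi_z\in F_z^{\,e}$ for $z\in Y$, there is a section of $\A^e_W$ which avoids $Z$ and is arbitrarily close to $\xi_z$ at each $z\in Y$.
\end{lemma}

\begin{proof}
The Chinese remainder theorem gives a section $\xi_0$ close to all the $\xi_z$. Let $I\subset\OO_v$ be a high power of the ideal of $Y$. Let $V$ be a finite-dimensional $k_v$-subspace generating the module $I^{\oplus e}$. The map $V\times W\to\A^e_W$, $(\eta,z)\mapsto\xi_0(z)+\eta(z)$, is affine linear and surjective on each fibre. So the inverse image of $Z$ has dimension at most $\dim V-1$, and it does not dominate $V$. Since $k_v$ is infinite, $\xi_0+\eta$ works for a general $\eta\in V$.
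\end{proof}

We apply this to two subsets. The first is the set of matrices of corank at least $2$, which has codimension $4$.

The second is the set of skew-hermitian $\xi$ such that $h-\xi$ has corank at least $2$. In a geometric fibre, $h$ is a nondegenerate alternating matrix of size $n$ and $\xi$ is a symmetric matrix. A plane in the kernel of $h-\xi$ is then isotropic for $h$. For $n\geq4$ the isotropic planes depend on $2n-5$ parameters, and each imposes $2n-1$ independent affine linear conditions on $\xi$. For $n=2$ there are no such planes. So this set has codimension at least $4$.

\begin{prop}\label{good}
For every place $v$ there is a solution $\theta_v=(g_v,b_v)$ over $F_v$ with the following properties.
\begin{enumerate}
\item[(a)] At the points above each $x\in T$, it is as close to $\theta_x$ as we wish.
\item[(b)] The matrices $g_v$ and $b_v$ are regular and invertible at every non-split point of $U_v$.
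\item[(c)] There is $s_v\in\OO_v$ such that all zeros of $1+ts_v$ are split and $(1+ts_v)\theta_v$ is regular on $U_v\setminus P_v$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with any solution $\theta=(g,b)$ over $F_v$. Let $Y'$ be the finite set of points of $U_v\setminus P_v$ at which $g$ or $b$ is not regular or not invertible, and put $Y=T_v\cup Y'$. For $z\in T_v$ above $x$, let $\theta_z=\theta_x$. For $z\in Y'$, let $\theta_z$ be a solution over $F_z$ which is regular and invertible (\ref{integral}). By the transitivity of (\ref{action}), we have $\theta_z=(\gamma_z,\mu_z)\cdot\theta$ for some $\gamma_z$ and $\mu_z$.

The Cayley transforms
$$c(\xi)=(h-\xi)^{-1}(h+\xi),\qquad \xi^*=-\xi,$$
form a dense Zariski open subset of $\Sp(h)$. Hence they are dense in $\Sp(h)(F_z)$, and we can choose $\xi_z$ with $c(\xi_z)$ close to $\gamma_z$. By (\ref{position}), there are $\xi$ and $\mu$ over $F_v$, close to $\xi_z$ and $\mu_z$ for $z\in Y$, such that outside $Y\cup P_v$ the matrices $h-\xi$ and $\mu$ are regular and of corank at most $1$.

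At a non-split point outside $Y$, corank one is impossible. So $h-\xi$, its adjoint $h+\xi$, and $\mu$ are invertible there. Therefore $\theta_v=(c(\xi),\mu)\cdot\theta$ satisfies (b) outside $Y$. It satisfies (b) on $Y'$, and it satisfies (a), because it is close to the $\theta_z$.

Let $Y''$ be the set of poles of $\theta_v$ in $U_v\setminus P_v$. These points are split, by (b). By (\ref{position}), choose $\delta\in D\otimes F_v$ which is close to $1$ on $T_v$, close to $0$ on $Y''$, and regular of corank at most $1$ at the other points of $C_v\setminus P_v$. Then $\Nrd(\delta)=1+ts_v$ with $s_v\in\OO_v$, and this gives (c).
\end{proof}

\section{Approximation}\label{approx}

Let $\theta=(g,b)\in\A^d$, and put $\Delta(\theta)=\Nrd(b)$, with $\Delta=1$ if $m=0$. When $\Delta(\theta)\neq0$, put
$$u(\theta)=(f\perp b)^{-1}g^*hg .$$
Write the reduced characteristic polynomial of $u(\theta)-1$ as
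$$X^n+\varphi_1(\theta)X^{n-1}+\dots+\varphi_n(\theta).$$
The functions $\Delta$ and $\Delta^n\varphi_i$ are polynomials on $\A^d$ with coefficients in $\OO[1/t]$. At a solution we have $u=1$, so all the $\varphi_i$ vanish.

\begin{theorem}\label{key}
There is $\theta=(g,b)\in\A^d(F)$ such that $g$ and $b$ are invertible, the pair $(f\perp b,\ g^*hg)$ is generic, and the forms $\pi_i$ attached to it in (\ref{spectral}) are hyperbolic over all test fields.
\end{theorem}

\begin{proof}
\emph{Step 1. Conditions along $T$.}
Let $\OO_T=(1+t\OO)^{-1}\OO$ be the semilocal ring of $C$ at $T$. For an integer $N$, choose $\theta_0\in\OO[1/t]^d$ with $\theta_0\equiv\theta_x \bmod t^N$ at every $x\in T$. Let $Z$ be a $d$-tuple of variables. Expand $\Delta$ and $\Delta^n\varphi_i$ around $\theta_x$, where $\Delta\neq0$ and $\varphi_i=0$. For $N$ large this gives
\begin{equation}\label{taylor}
\varphi_i(\theta_0+t^NZ)=\frac{\alpha_i(Z)}{(1+\beta(Z))^n},\qquad \alpha_i,\beta\in t\,\OO_T[Z].
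\end{equation}
Here $1+\beta=\Delta(\theta_0+t^NZ)/\Delta(\theta_0)$. We fix such $N$ and $\theta_0$. We shall look for $\theta$ of the form
$$\theta(\lambda)=\theta_0+t^N\frac{y}{1+ts},\qquad\lambda=(s,y)\in\OO\times\OO^d .$$

\emph{Step 2. A model.}
By Tsen's theorem, $D$ splits over $k'(C)$ for some finite extension $k'/k$. Choose a finite place $v_0$ which is totally split in $k'$. Then $D$ splits over $F_{v_0}$.

Choose a finite set $S$ of places containing $v_0$, the archimedean places and the dyadic places, so large that the following conditions hold.
\begin{itemize}
\item $C$ has a smooth projective model $\CC$ over the $S$-integers, with geometrically integral fibres.
\item The closures $\bar P$ and $\bar T$ in $\CC$ are disjoint, and $t$ lies in the ring $R$ of functions on $\CC\setminus\bar P$.
\item $\DD$ extends to an Azumaya algebra on $\CC\setminus\bar T$.
\item The coefficients of the $\alpha_i$ and of $\beta$ lie in $tR'$, where $R'=(1+tR)^{-1}R$.
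\end{itemize}
Every element of $1+tR'$ is a unit of $R'$. So (\ref{taylor}) shows that
\begin{equation}\label{small}
\lambda\in R\times R^d\quad\Longrightarrow\quad\varphi_i(\theta(\lambda))\in tR'\ \text{ for all } i.
\end{equation}

\emph{Step 3. Conditions at $S$.}
Let $v\in S\setminus\{v_0\}$. Take $\theta_v$ and $s_v$ as in (\ref{good}), with $\theta_v\equiv\theta_0\bmod t^N$ along $T_v$. Then $\theta_v=\theta(\lambda_v)$, where $\lambda_v=(s_v,y_v)\in\OO_v\times\OO_v^d$. Choose $M$ so large that, for each of these finitely many $v$, the point $\lambda_v$ lies in $\Pi\otimes k_v$, where $\Pi=H^0(C,\OO_C(MP))^{d+1}$. We regard $\Pi$ as an affine space over $k$.

Let $B_v$ consist of the points of $P_v$, the zeros of $1+ts_v$, and the remaining points of $U_v$ where $\Delta(\theta_v)$ vanishes. This is a finite set of split points.

Consider $\varphi_i(\theta(\lambda))$ as a rational function on $C_v\times\Pi_v$. It is regular at every point of $(C_v\setminus B_v)\times\{\lambda_v\}$. Above $T$ this follows from (\ref{taylor}), and elsewhere it holds because $\Delta^n\varphi_i$ is a polynomial. It vanishes on this set, since $\theta_v$ is a solution.

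Suppose that $v$ is not complex. Let $\mathbf C_v$ be the Berkovich space of $C_v$ if $v$ is finite, and let $\mathbf C_v=C(k_v)$ if $v$ is real. This space is compact. The points of $B_v$ in $\mathbf C_v$ have an open neighbourhood $\Omega_v$, disjoint from $T_v$, such that $\DD$ splits over the completed residue field of every point of $\Omega_v$. For real $v$ this is clear. For finite $v$, the local rings of $\mathbf C_v$ are henselian \cite[\S2.1]{Ber}, so the Severi--Brauer scheme of $\DD$ has an analytic section near each split point.

Fix $\varepsilon_v>0$ so small that a monic polynomial of degree $n$, whose other coefficients have absolute value less than $\varepsilon_v$, has all its roots of absolute value less than $\min(1,|4|_v)$. Since $\mathbf C_v\setminus\Omega_v$ is compact, $\lambda_v$ has a neighbourhood $N_v\subset\Pi(k_v)$ such that, for $\lambda\in N_v$,
\begin{equation}\label{close}
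\varphi_i(\theta(\lambda))\ \text{ is regular and of absolute value less than }\varepsilon_v\text{ on }\mathbf C_v\setminus\Omega_v .
\end{equation}
For complex $v$ put $N_v=\Pi(k_v)$.

\emph{Step 4. The choice of $\theta$.}
For invertible $b$, the map $g\mapsto g^*hg$ is dominant onto $\Sym_r(D)$. So the first two requirements of the theorem define a nonempty open subset of $\A^d_F$. They therefore define an open subset of $\Pi$. This subset is nonempty, because $k^d$ is Zariski dense in $\A^d_F$. Shrink one of the $N_v$ to a nonempty open set inside it.

The set $\Pi(k)\cap R^{d+1}$ is a module over the $S$-integers which spans $\Pi(k)$. By strong approximation away from $v_0$, it contains a point $\lambda$ lying in $N_v$ for every $v\in S\setminus\{v_0\}$. We put $\theta=\theta(\lambda)$ and $\varphi_i=\varphi_i(\theta)$.

Let $L$ be a field factor of $F[u(\theta)]$, let $u\in L$ be the image of $u(\theta)$, and let $\pi$ be the corresponding Pfister form. Thus $u-1$ is a root of $X^n+\sum\varphi_iX^{n-i}$. Let $E$ be a test field of $L$ above a place $v$. It remains to show that $\pi_E$ is hyperbolic.

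\emph{Step 5. Test fields above $S$.}
If $v=v_0$, then $D_E$ is split. Otherwise $E$ determines a point $z\in\mathbf C_v$, in one of three ways.
\begin{itemize}
\item If $v$ is finite and the valuation of $E$ extends $v$, then $z$ is its restriction to $F_v$.
\item If $v$ is finite and the valuation of $E$ is trivial on $k_v$, then $z$ is its centre.
\item If $v$ is real, then $z$ is the centre of the convex hull of $\R$ in $E$. This hull is a henselian valuation ring with residue field $\R$.
\end{itemize}
If $z\in\Omega_v$, then $D_E$ is split; in the last two cases we use Hensel's lemma. Suppose that $z\notin\Omega_v$. In the first case (\ref{close}) gives $|u-1|<|4|$. In the other two cases $u$ is integral, and its residue $\bar u$ satisfies $|\bar u-1|<\min(1,|4|_v)$. In all three cases $u$ is a square in $E$. So $\pi_E$ is hyperbolic.

\emph{Step 6. Test fields outside $S$.}
If the valuation of $E$ extends $v$, let $O$ be its valuation ring. If it is trivial on $k_v$, let $O$ be the inverse image of the ring of integers of its residue field, which is a finite extension of $k_v$. In either case $O$ is a henselian valuation ring of $E$ with odd residue characteristic. Its centre $\zeta$ on $\CC$ lies in the fibre above $v$. There are three possibilities.

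Suppose that $\zeta\in\bar T$. Then $R'\subset O$, and $t$ lies in the maximal ideal of $O$. By (\ref{small}), $u\equiv1$ modulo this ideal. So $u$ is a square.

Suppose that $\zeta$ is a closed point outside $\bar T$. Then $\DD$ is Azumaya at $\zeta$, and the residue field of $\zeta$ is finite. So $D_E$ is split.

Suppose that $\zeta$ is the generic point of the fibre. Then $O$ is a complete discrete valuation ring whose residue field is a global function field. Since $\bar T$ meets the fibre, no element of $1+tR$ vanishes at $\zeta$. Hence $R'\subset O$. By (\ref{small}), $u$ is a root of a monic polynomial over $R'$ whose constant term is a unit, so $u\in O^*$. Moreover $D$ is unramified at $\zeta$. Thus $\pi_E$ is a unimodular form of dimension $8$. Its reduction is isotropic, since a global function field has $u$-invariant $4$. Hence $\pi_E$ is isotropic, and so hyperbolic.
\end{proof}

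\section{Main theorems}\label{main}

\begin{theorem}\label{main1}
Let $h$ and $f$ be forms over a central simple $F$-algebra with a symplectic involution. If $h$ represents $f$ over every $F_v$ and every $F_x$, then $h$ represents $f$ over $F$.
\end{theorem}

\begin{proof}
Take $(g,b)$ as in (\ref{key}). By (\ref{kato}) the forms $\pi_i$ are hyperbolic. By (\ref{spectral}) we get $h\simeq g^*hg\simeq f\perp b$.
\end{proof}

\begin{remark}
The fields $F_x$ cannot be omitted. Take $k=\Q(\sqrt2)$, $F=k(t)$, $D=(-1,-1)$ and $h=\langle1,\sqrt2\rangle\perp t\langle1,-\sqrt2\rangle$. Over each $k_v$ one of the two binary hermitian forms is hyperbolic. Each of them is definite at one real place, so $h$ is anisotropic over $k((t))$.
\end{remark}

For isometry, the fields $F_v$ suffice.

\begin{theorem}\label{main2}
Let $G$ be a semisimple simply connected group over $F$ whose simple factors are all of type $C$. Then $H^1(F,G)\to\prod_vH^1(F_v,G)$ is injective.
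\end{theorem}

\begin{proof}
A finite extension of $F$ is again the function field of a curve over a number field. So by Shapiro's lemma we may assume that $G=\Sp(A,\sigma)$. The set $H^1(F,G)$ then classifies forms of rank one over $(A,\sigma)$ \cite[\S29]{KMRT}.

Let $h$ and $f$ be two such forms, isometric over every $F_v$. Write $F_x=\kappa((t))$. Each $\kappa_w((t))$ is a completion of some $F_v$ at a point above $x$, so $h\perp-f$ is hyperbolic over it. By Morita equivalence and (\ref{hyp}), the form $h\perp-f$ is hyperbolic over $F_x$; this is automatic if $A$ splits over $F_x$. So $h\simeq f$ over $F_x$, and (\ref{main1}) applies.
\end{proof}

\begin{theorem}\label{main3}
Let $\sigma$ be a symplectic involution on a central simple $F$-algebra $A$, and let $X$ be the variety of flags of isotropic right ideals of reduced dimensions $n_1<\dots<n_l$. If $X(F)\ne\emptyset$, then $\ind(A)$ divides every $n_i$. If $\ind(A)$ divides every $n_i$, the following are equivalent.
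\begin{enumerate}
\item[(i)] $X(F)\neq\emptyset$.
\item[(ii)] $X$ has a point over every $F_v$ and every $F_x$.
\item[(iii)] $X$ has a point over the completion of $F$ at every rank one valuation.
\end{enumerate}
\end{theorem}

\begin{proof}
The reduced dimension of a right ideal is a multiple of the index, which gives the first assertion. The rest is trivial if $A$ is split. Otherwise $\sigma$ is adjoint to a form $h$ over a division algebra $D$. Under the divisibility hypothesis, $X$ has a point over an extension of $F$ if and only if $h$ represents there the hyperbolic form of rank $2n_l/\deg D$. So (ii) implies (i), by (\ref{main1}). Clearly (i) implies (iii).

Assume (iii). Then $X(F_x)\neq\emptyset$ for all $x$. For complex $v$, the algebra $A$ splits over $F_v$, so $X(F_v)\neq\emptyset$.

Let $v$ be finite. The group $\Sp(A,\sigma)$ is connected and rational, and it acts transitively on the points of $X$ over every field. By Mehmeti's theorem \cite[\S3]{Me}, $X(F_v)\neq\emptyset$ provided that $X$ has a point over each completion of $F_v$ at a rank one valuation which extends $v$ or is trivial on $k_v$. Each of these contains a completion of $F$ as in (iii). This is clear except at a closed point of $C_v$ which is transcendental over $k$. There the residue field is a finite extension of $k_v$ containing $F$, and we use its $v$-adic valuation.

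Let $v$ be real. Spread $X$ out to a smooth projective scheme over an open subset $U'$ of $C$. The real points of $U'$ which are algebraic over $k$ are dense, and the fibres above them have real points. By properness, so do all the real fibres. Hence $X$ has a point over every real closure of $F_v$. Then $X(F_v)\neq\emptyset$, by Scheiderer's Hasse principle for homogeneous spaces over function fields of real curves \cite{Sc}.
\end{proof}

We turn to odd degree extensions.

\begin{lemma}\label{oddlocal}
Let $E$ be one of the fields $F_v$ or $F_x$, and let $D$ be a division algebra over $E$ with a symplectic involution. An anisotropic form $h$ over $D$ stays anisotropic over every extension $E'/E$ of odd degree.
\end{lemma}

\begin{proof}
For $E=F_x$ this is (\ref{oddcdvf}). If $\deg D=2$, apply Springer's theorem to the trace form of $h$. This covers the archimedean places. For finite $v$, every class of exponent $2$ over $F_v$ has index at most $4$ \cite{Sa,PS}, and the finite extensions of $F_v$ have $u$-invariant $8$ \cite{Le}. So assume that $v$ is finite and $\deg D=4$. Let $r$ be the rank of $h$.

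We first show that $r\leq3$, by the method of Leep \cite{Le}. The equation $h(y,y)=0$ is a system of $6$ quadratic forms in $16r$ variables over $E$. Suppose that $r\geq4$, so that $16r>8\cdot6$. Restrict scalars to $k_v(t)$ and substitute polynomials of large degree for the variables. We obtain a system of $\rho$ quadratic forms in more than $4\rho$ variables over $k_v$. By Heath-Brown \cite{HB}, it has a nontrivial zero over any finite extension whose residue field has at least $(2\rho)^\rho$ elements. Choosing an unramified extension of large odd degree, we see that $h$ becomes isotropic over a cyclic extension of $E$ of odd degree. But anisotropic hermitian forms stay anisotropic over Galois extensions of odd degree prime to the index \cite[Corollary 8.5]{No}. So $r\le3$.

Forms which become isometric over $E'$ are isometric \cite{BL}. This settles the case $r=2$, and the case $r=1$ is clear. Suppose that $r=3$ and $h_{E'}\simeq\langle a'\rangle\perp H$, with $H$ a hyperbolic plane.

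For a form $\ell$, let $T_\ell$ be the quadratic form $y\mapsto\Trd(y^2)$ on the self-adjoint endomorphisms of $\ell$. Decomposing into blocks, we find that $(T_h)_{E'}$ is Witt equivalent to $T_{\langle a'\rangle}\perp (T_H)_{E'}$. We have $T_{\langle a'\rangle}\simeq\langle1\rangle\perp q'$, where $q'$ is a $5$-dimensional form whose even Clifford algebra is $D_{E'}$ with the involution adjoint to $a'$ \cite[\S15.C]{KMRT}. So the Witt class of $q'$ comes from $E$. By Springer's theorem, $q'\simeq q_{E'}$ for some $q$ over $E$.

Since $[E':E]$ is odd, $C_0(q)\simeq D$. The canonical involution of $C_0(q)$ is adjoint to a form $\langle a\rangle$, and $\langle a'\rangle\simeq\langle\lambda a\rangle$ for some $\lambda\in E'^*$. The $10$-dimensional form $q'\perp-\lambda q'$ is isotropic, so $\lambda=q'(y)q'(y')$ for some vectors $y,y'$. The element $yy'\in C_0(q')$ is then a similitude with multiplier $\lambda$. Hence $\langle a'\rangle\simeq\langle a\rangle_{E'}$. By \cite{BL} we get $h\simeq\langle a\rangle\perp H$, a contradiction.
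\end{proof}

\begin{cor}\label{springer}
Let $\sigma$ be a symplectic involution on a central simple $F$-algebra. If $\sigma$ becomes isotropic over an extension $L/F$ of odd degree, then $\sigma$ is isotropic.
\end{cor}

\begin{proof}
We may assume that $\sigma$ is adjoint to a form $h$ over a division algebra $D\neq F$. As $D_L$ is a division algebra, $h_L$ represents the hyperbolic plane $H$ over $D_L$. Let $E$ be one of the $F_v$ or $F_x$. The algebra $L\otimes_FE$ has a field factor $E'$ of odd degree over $E$. By Morita equivalence and (\ref{oddlocal}), the maximal totally isotropic submodules of $h_E$ and of $h_{E'}$ have the same reduced dimension. So $h_E$ represents $H$. Now apply (\ref{main1}).
\end{proof}

\section{Quadratic forms}\label{quad}

Let $k_0$ be a field and $c\in k_0$. Over $k_0(y)$, consider the quadratic forms
$$\psi(z_1,z_2)=(y^2-c)(z_1^2-z_2^2)+2(1+c)y\,z_1z_2,\qquad q_\rho=(\rho\times\langle1\rangle)\perp\psi .$$
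The determinant of $\psi$ is $-(y^2+1)(y^2+c^2)$. The obstruction below is the parity of the degree of an isotropic line bundle. Conditions on line bundles also enter Benoist's representation theorem \cite{Ben}.

\begin{lemma}\label{parity}
If $c$ is positive for one ordering of $k_0$ and negative for another, then $q_\rho$ is anisotropic for every $\rho$.
\end{lemma}

\begin{proof}
Suppose that $\sum x_j^2+\psi(z_1,z_2)=0$, where the $x_j$ and $z_j$ are polynomials with no common factor. Since $k_0$ is formally real, $(z_1,z_2)\neq0$. Let $e$ be the larger of the degrees of $z_1$ and $z_2$. We claim that, over any real closed field, $e$ is odd if $c>0$ and even if $c<0$. This gives a contradiction. By Tarski's principle it is enough to prove the claim over $\R$.

The polynomial $z=z_1+iz_2$ has degree $e$. It has no real root, since at such a root all the $x_j$ would vanish as well. Put
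$$W=(y-i)(y-ic)z^2 .$$
On the real line, $W$ has no zero and $\operatorname{Re}W=\psi(z_1,z_2)\leq0$. So the argument of $W$ changes by at most $\pi$ along the line. This change equals $\pi(n_+-n_-)$, where $n_+$ and $n_-$ count the roots of $W$ in the upper and lower half planes. As $n_++n_-$ is even, we get $n_+=n_-$. Let $e_+$ and $e_-$ count the roots of $z$ in the same way. Then
$$1+\operatorname{sign}(c)+2(e_+-e_-)=0,\qquad e_++e_-=e,$$
and the claim follows.
\end{proof}

\begin{theorem}\label{counter1}
Let $k=\Q(\sqrt2)$, $c=\sqrt2$, $F=k(y)$ and $\rho\geq3$. Then $q_\rho$ is anisotropic over $F$, and isotropic over every $F_v$ and every $F_x$.
\end{theorem}

\begin{proof}
Anisotropy follows from (\ref{parity}). The algebra $(-1,-1)$ is split at all finite places of $k$. So $\langle1,1,1\rangle$ is isotropic over $k_v$ for finite $v$, and over every totally imaginary extension of $k$. For real $v$, the form $\psi$ is totally indefinite over $F_v$, so $q_\rho$ is isotropic by Witt's theorem.

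There remain the points $x$ whose residue field has a real place. At such a point $\psi$ is unimodular, after scaling by $y^{-2}$ if $x=\infty$. The reduction of $q_\rho$ is then a totally indefinite form of dimension at least $5$ over a number field. So it is isotropic, and Hensel's lemma applies.
\end{proof}

Auel and Suresh \cite{AS} showed that the local-global principle for discrete valuations fails, for forms of dimension $2^n$, over function fields of transcendence degree $n\geq2$ over algebraically closed fields of characteristic $0$. Over a complete base field we get counterexamples of unbounded dimension with $n=2$.

\begin{theorem}\label{counter2}
Let $K=\R((t))$ and $k_0=K(x)(c)$, where $c^2=1+t/(1+x^2)^2$. Let $\rho\geq5$. Then $q_\rho$ is anisotropic over $k_0(y)$. It is isotropic over the henselization of $k_0(y)$ at every nontrivial valuation $w$ whose ring contains $\R[[t]]$.
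\end{theorem}

\begin{proof}
Every ordering of $K(x)$ has two extensions to $k_0$, giving opposite signs to $c$. So (\ref{parity}) gives anisotropy.

Let $\kappa$ be the residue field of $w$. The field $\kappa(\sqrt{-1})$ is $C_2$. So if $\kappa$ is not formally real, its level is at most $4$, and $\rho\times\langle1\rangle$ is isotropic over the henselization. If $\kappa$ is formally real and $w(t)>0$, then $c^2$ and $(y^2+c^2)/(y^2+1)$ both reduce to $1$. So $\psi$ is hyperbolic over the henselization.

Finally, suppose that $\kappa$ is formally real and $w$ is trivial on $K$. Then $c$ is a unit, and $\psi$ or $y^{-2}\psi$ is unimodular. If $\kappa$ is finite over $K$, the henselization is also henselian for the composite of $w$ with the $t$-adic valuation of $\kappa$, and the previous cases apply. Otherwise $\kappa$ is the function field of a curve over $K$. Composing $w$ with the divisorial discrete valuations of $\kappa$ and using the cases already treated, we see that the reduction of $q_\rho$ is isotropic at all these valuations. By \cite[Theorem 3.1]{CTPS} it is isotropic over $\kappa$, and Hensel's lemma concludes the proof.
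\end{proof}

\end{document}
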